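\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{fact}{Fact}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Eid}{\mathbb{E}^{\mathrm{id}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathbf{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Seed}{\mathsf{Seed}}
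\newcommand{\CB}{\mathsf{CB}}
\newcommand{\FRS}{\mathsf{FRS}}
\newcommand{\Samp}{\mathsf{Samp}}
\newcommand{\hash}{\mathsf{hash}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Sumsets of Subpolynomial Entropy\\ Have Explicit Low-Error Extractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct explicit extractors with negligible error for the sum of two independent sources over $\F_2^n$, each of min-entropy $n^{o(1)}$. Published constructions with negligible error need min-entropy linear in $n$. We prove the following for every $k\geq 2^{C\sqrt{\log n\log\log n}}$.
\begin{enumerate}
\item \textbf{Low-error sumset extractors.} A polynomial-time function extracts $\Omega(k)$ bits, with error $2^{-k^{\Omega(1)}}$, from every sumset source of min-entropy $k$. This also handles interleaved sources, and space-$s$ sources of min-entropy $2s+k$.
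\item \textbf{Low-error non-malleable extractors.} The same function is non-malleable when the two summands are tampered with separately. In particular, it is a non-malleable two-source extractor. Published constructions of these with negligible error need min-entropy $\Omega(n/\log n)$.
\end{enumerate}
The main tool is a way for a sumset source to generate its own seed. The seed is unpredictable, and yet each of its values is indicated, up to negligible error, by a short signed sum of combinatorial rectangles. The second property lets us apply the seed to the source that produced it.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper studies the following question:
\begin{center}
\emph{How much entropy is needed to extract from a sumset efficiently, with negligible error?}
\end{center}
An \emph{$(n,k)$-source} is a random variable over $\F_2^n$ that takes no value with probability above $2^{-k}$. An \emph{$(n,k)$-sumset source} is a sum $\A+\B$ of two independent $(n,k)$-sources. A function $\Ext:\F_2^n\to\F_2^m$ is a \emph{$(k,\eps)$-sumset extractor} if $\Ext(\A+\B)$ is $\eps$-close to uniform for every such source. The model is due to Chattopadhyay and Li \cite{CL16}. It includes affine sources and pairs of independent sources, even if their bits are interleaved in an unknown order, and small-space sources reduce to it.

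Alrabiah, Goodman, Mosheiff, and Ribeiro showed that sumset extractors can be found among low-degree polynomials.

\setcounter{theorem}{-1}
\begin{theorem}[\cite{AGMR25}]
There is a constant $C$ such that if $k\geq Cd(n/\eps^2)^{1/\lfloor d/2\rfloor}$, then a random degree $d$ polynomial over $\F_2^n$ is a $(k,\eps)$-sumset extractor with high probability.
\end{theorem}

For $d=\Theta(\log(n/\eps))$ the entropy is optimal up to a constant, but the polynomial has superpolynomially many coefficients. For constant $d$ the polynomial is small, but the guaranteed error is only inverse polynomial. The same authors conjectured that constant degree already gives exponentially small error at entropy $n^{O(1/d)}$. That would yield efficient, though not explicit, low-error sumset extractors for every polynomial entropy.

\subsubsection*{Explicit extractors}

We call a function \emph{explicit} if it is computable in deterministic polynomial time. Explicit constructions come in two families.

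The first has low entropy and large error. Chattopadhyay and Zuckerman \cite{CZ19} extracted from two independent sources of polylogarithmic entropy, Chattopadhyay and Liao \cite{CL22} did the same for sumsets, and Li \cite{Li23} reached entropy $O(\log n)$. The error in these works is at best $n^{-O(1)}$, which is too large for cryptography.

The second has small error and high entropy. It begins with the two-source extractors of Chor and Goldreich \cite{CG88} and Bourgain \cite{Bou05}, for entropy rate near $1/2$. Very recently, Li \cite{Li26} and Lewko \cite{Lew26} obtained exponentially small error at every constant entropy rate, and Li's result extends to sumsets. Li also reports unpublished work of Doron and Goodman, which gives two-source extractors for entropy $k\geq n^{1-\alpha}$ with error $2^{-k^\alpha}$, for some constant $\alpha>0$. (We know that work only through its description in \cite{Li26}.)

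\subsubsection*{Key questions}

For sumsets, then, the published record with negligible error is linear entropy. So we ask:
\begin{center}
\emph{Are there explicit low-error sumset extractors for entropy $n^\delta$, for every $\delta>0$?}
\end{center}
Cryptographic applications often need more: the output should look uniform even to someone who sees the output on a tampered input \cite{CG14,CGL16}.

\begin{definition}[Non-malleable sumset extractor]
A function $\Ext:\F_2^n\to\F_2^m$ is a \emph{$(k,\eps)$-non-malleable sumset extractor} if the following holds. Let $\A,\B$ be independent $(n,k)$-sources, let $f,g:\F_2^n\to\F_2^n$ be arbitrary, and put $\W=\A+\B$ and $\W'=f(\A)+g(\B)$. If $\Pr[\W=\W']=0$, then
\[
(\Ext(\W),\Ext(\W'))\approx_\eps(\U_m,\Ext(\W')).
\]
\end{definition}

This generalizes non-malleable two-source extractors. Those are known for polylogarithmic entropy with polynomially small error \cite{LZ24}, and for entropy $\Omega(n/\log n)$ with negligible error \cite{Li26}. Our second question is:
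\begin{center}
\emph{Can low-error extractors for such small entropy also be non-malleable?}
\end{center}

\subsection{Our results}

We answer both questions positively, with one construction.

\subsubsection{Low-error extractors for sumset sources}

\begin{theorem}[Low-error sumset extractors]\label{thm:sumset}
There are constants $C,c>0$ such that for all large $n$ and all $2^{C\sqrt{\log n\log\log n}}\leq k\leq n$, there is an explicit $(k,2^{-k^c})$-sumset extractor $\Ext:\F_2^n\to\F_2^{\lfloor ck\rfloor}$.
\end{theorem}

The entropy requirement is $n^{o(1)}$, and the error is negligible in $n$ over the whole range. The theorem has three limitations. It does not reach polylogarithmic entropy. Its error is not $2^{-\Omega(k)}$, so at constant entropy rate the extractor of \cite{Li26} is better. Finally, our function is not a low-degree polynomial, so we do not settle the conjecture of \cite{AGMR25} about random polynomials.

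\subsubsection{Low-error non-malleable extractors}

\begin{theorem}[Low-error non-malleable sumset extractors]\label{thm:nm}
The function in Theorem~\ref{thm:sumset} can be taken to be a $(k,2^{-k^c})$-non-malleable sumset extractor.
\end{theorem}

\begin{corollary}\label{cor:apps}
For a large enough constant $C$ and all $2^{C\sqrt{\log n\log\log n}}\leq k\leq n$, the following explicit objects exist, with output length $\Omega(k)$ and error $2^{-k^{\Omega(1)}}$.
\begin{itemize}
\item \textbf{Two independent sources}: a non-malleable extractor for two independent $(n,k)$-sources, tampered by two functions of which at least one has no fixed points. The bits of the two sources may be interleaved in an unknown order.
\item \textbf{Small-space sources}: an extractor for space-$s$ sources on $n$ bits with min-entropy $2s+k$.
\end{itemize}
\end{corollary}

The term $2s$ in the second item is necessary \cite{KRVZ11}.

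\paragraph{Self-generated seeds} Our main tool is the next theorem. A \emph{rectangle} is an event of the form $\{\A\in R_A,\ \B\in R_B\}$. For a real function $F$ of $(\A,\B)$, let $\|F\|$ be the minimum of $\sum_i|c_i|$ over all ways of writing $F=\sum_ic_i\one_{R_i}$ with rectangles $R_i$.

\begin{theorem}[Sumset sources generate their own seeds]\label{thm:seed}
There is an integer constant $c_0\geq1$ such that the following holds for all large $n$ and all integers $\Lambda$ with $2^{\sqrt{\log n\log\log n}}\leq\Lambda\leq n$. Put $K=\lfloor\Lambda/2\rfloor$ and $\kappa=\Lambda^{c_0}$. There is an explicit $\Seed:\F_2^n\to\zo^K$ such that, for all independent $\A,\B\sim\F_2^n$:
\begin{enumerate}
\item If $\A$ and $\B$ have min-entropy at least $\kappa$, then $\Pr[\Seed(\A+\B)=z]\leq2^{1-K}$ for every $z$.
\item For all $f,g:\F_2^n\to\F_2^n$ and all $z,z'$, there is a function $P$ of $(\A,\B)$ with $\|P\|\leq2^\kappa$ and
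\[
\E\,\bigl|\one[\Seed(\A+\B)=z,\ \Seed(f(\A)+g(\B))=z']-P\bigr|\leq2^{-3\Lambda}.
\]
\end{enumerate}
\end{theorem}

The first property says that $\Seed$ is a condenser. For two independent sources, low-error condensers were built by Ben-Aroya, Cohen, Doron, and Ta-Shma \cite{BCDT19}. The second property is what turns a condenser into an extractor.

\subsubsection*{Organization}

Section~\ref{sec:overview} sketches the proof and credits the ideas it borrows. Section~\ref{sec:prelims} collects standard tools, and Section~\ref{sec:cb} builds the correlation breaker that we need. Section~\ref{sec:seed} is the core of the paper and proves Theorem~\ref{thm:seed}. Section~\ref{sec:final} deduces the remaining results, and Section~\ref{sec:open} lists open problems.

\section{Overview of our techniques}\label{sec:overview}

Throughout, think of Alice as holding $\A$ and Bob as holding $\B$.

\subsection{From seeds to extractors}

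Suppose we had an independent uniform seed $z$. We could hash $\W=\A+\B$ by a linear map chosen by $z$, and apply a low-error extractor for very high entropy to the result. For most $z$, the output would have tiny bias on \emph{every} rectangle, say $2^{-\sigma}$. We can make $\sigma$ much larger than the length of $z$.

Now take $z=\Seed(\W)$. By the first part of Theorem~\ref{thm:seed}, this seed is rarely bad. It is of course correlated with $\W$. But by the second part, the event $\Seed(\W)=z$ is close to a signed sum of rectangles of total weight $2^\kappa$. If $\sigma\gg\kappa$, the output stays unbiased on this event. Non-malleability follows in the same way, once we attach a short hash of $\W$ as \emph{advice}, as in \cite{CGL16}.

\subsection{Sumset sources generate their own seeds}

The two parts of Theorem~\ref{thm:seed} pull in opposite directions. The first says that the seed is far from constant on every large rectangle, so no short protocol computes it. The second says that it behaves like the output of a short protocol if negative weights are allowed. The NOR of many rare events can have both properties. To force it to be $1$ one must control all of the events, and yet a few terms of inclusion--exclusion approximate it.

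\paragraph{One level} The framework of \cite{CZ19,CL22} turns $\W$ into many bits, of which most have limited independence and the rest are arbitrary. Inclusion--exclusion handles the good bits. Nothing controls the bad ones, and there are far more than $k$ of them, so we cannot afford to reveal them.

\paragraph{A tree} We therefore shorten the input gradually. A \emph{node} holds a linear image of $\W$. Its grandchildren hold blocks of a folded Reed--Solomon encoding of that image, each shorter by a factor $\Lambda$. The value of a vertex is the NOR of the values of its children, and each value equals $1$ with small probability.

Call a node \emph{dead} if Alice's or Bob's share of its string lies in a certain short list. A dead node is \emph{cheap}, however large its subtree: one player names a position in the list, and the other computes the value. A living node has few dead grandchildren, by list recovery. Two layers of NOR gates are resilient to a few corrupted inputs, so a living node is \emph{rarely active}. We expand the living vertices by inclusion--exclusion, one layer at a time, and pay for the dead ones by communication.

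Each layer multiplies the degree of the expansion by $\mathrm{polylog}(n)$, and there are $O(\log n/\log\Lambda)$ layers. The total cost is $\Lambda^{O(1)}\cdot(\log n)^{O(\log n/\log\Lambda)}$, which is smallest at $\log\Lambda\approx\sqrt{\log n\log\log n}$.

\paragraph{The dead set is random} For sumsets, a subtree is cheap only if it reads nothing but its own string. Hence a node can die on either side, and the set of dead nodes depends on both $\A$ and $\B$. We cannot condition on this set, since it may determine both inputs. So we never reduce to a source with a fixed set of good bits. Instead we use the fact that ``$v$ is alive'' is a rectangle. The leaves have limited independence on every rectangle, and we show that this property survives each layer of the expansion.

\paragraph{Borrowed ideas} The resilient gate is in the spirit of \cite{BL85,AL93}, and trees of substrings were used for dispersers in \cite{BRSW12}. Inclusion--exclusion under limited independence goes back to \cite{EGLNV98}. Our leaves follow \cite{CL22}, including the use of a disperser from \cite{BDT17}. Our correlation breaker is a variant of those in \cite{Coh16,CGL16,Li16,CL22}.

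\section{Preliminaries}\label{sec:prelims}

\paragraph{Notation} Random variables are usually boldface, $\U_m$ is uniform over $\F_2^m$, and logarithms are base $2$. For numbers $x_i$ and a set $S$ of indices, we write $x_S=\prod_{i\in S}x_i$.

\subsection{Probability}

We write $\X\approx_\eps\Y$ if the statistical distance is at most $\eps$. We let $\dist(\X\mid\T)$ be the statistical distance between $(\X,\T)$ and $(\U,\T)$, where $\U$ is uniform and independent of $\T$. The average conditional min-entropy is $\widetilde H_\infty(\X\mid\T)=-\log\E_{\tau\sim\T}\max_x\Pr[\X=x\mid\T=\tau]$. It drops by at most $b$ when we condition on $b$ more bits \cite{DORS08}.

\begin{fact}[Bonferroni]\label{fact:bonf}
Let $x_i\in\zo$, let $N=\sum_ix_i$, and let $r\geq1$. Then
\[
\Bigl|\prod_i(1-x_i)-\sum_{|S|<r}(-1)^{|S|}x_S\Bigr|\leq\sum_{|S|=r}x_S=\binom Nr.
\]
\end{fact}
Indeed, the left side is $0$ if $N=0$, and is $\binom{N-1}{r-1}$ otherwise.

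\paragraph{Rectangles} The quantity $\|\cdot\|$ is a norm. Since rectangles are closed under intersection, $\|FG\|\leq\|F\|\cdot\|G\|$. If a Boolean $F$ is determined by the transcript of a deterministic $b$-bit protocol between Alice and Bob, then $\|F\|\leq2^b$. If $|\E[\one_R\,\xi]|\leq\gamma$ for all rectangles $R$, then $|\E[F\xi]|\leq\gamma\|F\|$.

\subsection{Extractors and codes}

A \emph{linear $(k,\eps)$-extractor} is a map $E:\F_2^n\times\zo^s\to\F_2^m$ that is linear in its first argument and satisfies $\dist(E(\X,\U_s)\mid\U_s,\T)\leq\eps$ whenever $\widetilde H_\infty(\X\mid\T)\geq k$ and $\U_s$ is independent of $(\X,\T)$. We use the strong extractor of Trevisan \cite{Tre01} and Raz, Reingold, and Vadhan \cite{RRV02}, in average-case form \cite{DORS08}.

\begin{lemma}\label{lem:ext}
There is an integer constant $C_0\geq2$ such that if $\eps\leq1/4$ and $C_0(m+\log^2(n/\eps))\leq k\leq n$, then there is a linear $(k,\eps)$-extractor $\F_2^n\times\zo^s\to\F_2^m$ with $s\leq C_0\log^2(n/\eps)/\log(k/m)$. It is computable in time $\mathrm{poly}(n,\log(1/\eps))$.
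\end{lemma}

Seeds may be padded to any greater length. We also need list recovery of folded Reed--Solomon codes. The argument is that of Guruswami and Rudra \cite{GR08}, and we include it for the parameters.

\begin{lemma}\label{lem:frs}
Let $\gamma$ generate $\F_Q^*$, let $N'\leq N<Q$, and let $GN'<Q$. View $u\in\F_Q^N$ as a polynomial of degree less than $N$, and for $0\leq\nu<G$ put
\[
\FRS_\nu(u)=\bigl(u(\gamma^{\nu N'}),u(\gamma^{\nu N'+1}),\dots,u(\gamma^{\nu N'+N'-1})\bigr)\in\F_Q^{N'}.
\]
Let $1\leq m\leq N'/2$, and let $\cL_\nu\subseteq\F_Q^{N'}$ satisfy $\sum_\nu|\cL_\nu|<2^m$. Then at most $Q^m$ strings $u$ have $\FRS_\nu(u)\in\cL_\nu$ for $2(m+1)N/N'$ or more values of $\nu$.
\end{lemma}
\begin{proof}
Choose a nonzero $P(X,Y_0,\dots,Y_{m-1})$, of degree less than $N$ in $X$ and multilinear in the $Y_i$, with $P(\gamma^{\nu N'+i},y_i,\dots,y_{i+m-1})=0$ for all $\nu$, all $y\in\cL_\nu$, and $0\leq i\leq N'-m$. It exists because there are $N2^m$ coefficients and fewer constraints. For $u$ as in the statement, $P(X,u(X),u(\gamma X),\dots,u(\gamma^{m-1}X))$ has degree less than $(m+1)N$ and at least $(m+1)N$ roots. So it is zero.

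The polynomial $X^{Q-1}-\gamma$ is irreducible over $\F_Q$, and modulo it we have $u(\gamma X)\equiv u(X)^Q$. Thus, in the quotient field, $u$ is a root of $P(X,Y,Y^Q,\dots,Y^{Q^{m-1}})$. This polynomial in $Y$ has degree less than $Q^m$. It is nonzero, since $N\leq Q-1$ and distinct multilinear monomials give distinct powers of $Y$. Finally, distinct strings $u$ have distinct residues.
\end{proof}

\section{Correlation breakers work on rectangles}\label{sec:cb}

A correlation breaker makes its output independent of related outputs, provided that their advice strings differ from its own. We need a version in which all sources and seeds are sums, and whose guarantee holds on rectangles.

\begin{lemma}\label{lem:cb}
There is an integer constant $C_1$ such that the following holds. Let $n,t,\ell,m,\sigma$ be positive integers with $\sigma\geq\max\{2,t,\ell,\log n\}$. Put $d=C_1(tm+\sigma^8)$, and suppose $n\geq(t+4)d$. Then there is an explicit $\CB:\F_2^n\times\F_2^d\times\zo^\ell\to\F_2^m$ with this property.

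Let $\A,\B$ be independent and let $t'\leq t$. For $0\leq j\leq t'$, let $\X^j=\X^j_A+\X^j_B$ and $\Y^j=\Y^j_A+\Y^j_B$, where the shares with subscript $A$ are functions of $\A$, and those with subscript $B$ are functions of $\B$. Fix strings $\alpha^j$ with $\alpha^j\neq\alpha^0$ for $j\geq1$, and put $\OO^j=\CB(\X^j,\Y^j,\alpha^j)$. Let $R=R_A\times R_B$ be a rectangle such that, for all $x$ and $y$,
\begin{equation}\label{eq:cbhyp}
\Pr[\A\in R_A,\ \Y_A^0=y]\leq4\cdot2^{-d},\qquad\Pr[\B\in R_B,\ \X_B^0=x]\leq2^{-(t+4)d}.
\end{equation}
Then for every function $\phi$ with values in $[0,1]$,
\[
\bigl|\E\bigl[\one_R\cdot\bigl(\phi(\OO^0,\OO^1,\dots,\OO^{t'})-\phi(\U_m,\OO^1,\dots,\OO^{t'})\bigr)\bigr]\bigr|\leq2^{-\sigma}.
\]
\end{lemma}

The proof repeats one step, which we isolate first.

\begin{claim}\label{claim:step}
Consider a deterministic protocol with fixed message lengths between two parties with independent inputs. Suppose that after transcript $\T$, party 1 knows a string $\mathbf Q$. Party 1 now sends $b$ bits, party 2 replies, and party 1 sends one more message, giving the transcript $\T'$. Let $\X$ be a function of party 2's input, whose min-entropy exceeds the number of bits party 2 sends in $\T'$ by at least $k$. If $E$ is a linear $(k,\eps)$-extractor, then
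\[
\dist(E(\X,\mathbf Q)\mid\T')\leq\dist(\mathbf Q\mid\T)+2^b\eps.
\]
\end{claim}
\begin{proof}
For a string $M\in\zo^b$, let $\mathbf V_M$ be the reply that party 2 would give to $M$. Let $\delta(\tau,M,q)$ be the value of $\dist(E(\X,q)\mid\mathbf V_M)$ conditioned on $\T=\tau$. The two inputs are independent given $\T$. So if $\mathbf M$ is the actual message, the left side is at most
\[
\E\,\delta(\T,\mathbf M,\mathbf Q)\leq\E\max_M\delta(\T,M,\mathbf Q)\leq\dist(\mathbf Q\mid\T)+\sum_M\E\,\delta(\T,M,\U).
\]
For fixed $M$, the pair $(\T,\mathbf V_M)$ is determined by party 1's input and party 2's messages. Hence $\widetilde H_\infty(\X\mid\T,\mathbf V_M)\geq k$, and each term of the sum is at most $\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cb}]
Put $\eps=2^{-4\sigma}$, $s_0=25C_0\sigma^2$, $b=2ts_0$, and $s_1=C_0(5\sigma+b)^2=O(\sigma^6)$. Lemma~\ref{lem:ext} gives the following linear extractors for entropy $k^*=C_0(m+2s_1)$. On $\F_2^n$ we take $E_0$, with seed length $s_0$ and error $\eps$, and $E_1$, with seed length $s_1$ and error $2^{-b}\eps$. On $\F_2^d$ we take $E$, with seed length $s_0$, error $\eps$, and output length $s_1$.

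On input $(x,y,\alpha)$, let $\beta\in\zo^{2\ell+1}$ consist of $\alpha$, its bitwise complement, and a final $0$. Let $q_0$ be the first $s_0$ bits of $y$, and $r_0=E_0(x,q_0)$. For $i=1,\dots,2\ell+1$, let
\[
q_i=\text{the first $s_{\beta_i}$ bits of }E(y,r_{i-1}),\qquad r_i=E_{\beta_i}(x,q_i).
\]
Each $r_i$ has $s_0$ bits, except the last, which has $m$ bits and is the output.

\emph{Reduction to a uniform seed.} We may assume $\Pr[\B\in R_B]\geq2^{-\sigma}$. Condition $\B$ on $R_B$, so that $\X_B^0$ has min-entropy at least $(t+3)d$. Replace $\A$ by a variable that takes each $a\in R_A$ with probability $\Pr[\A=a]/4$. Put the remaining mass on new values, and define the shares there so that $\Y_A^0$ is uniform. This is possible by \eqref{eq:cbhyp}. Since $4(4\ell+3)\eps\leq2^{-\sigma}$, it suffices to show in this new setting that
\begin{equation}\label{eq:cbgoal}
\dist(\OO^0\mid\A,\OO^1,\dots,\OO^{t'})\leq(4\ell+3)\eps.
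\end{equation}

\emph{The protocol.} Superscript $j$ refers to the $j$th evaluation of $\CB$. By linearity, $r_i^j$ is the sum of a share for each player, and a player who knows $q_i^j$ can compute their own share. Let $J_i$ be the set of $j$ such that $\beta^0_{i'}=1$ and $\beta^j_{i'}=0$ for some $i'\leq i$. We maintain three invariants after round $i$:
\begin{itemize}
\item Bob knows every $r_i^j$.
\item The transcript determines $r_i^j$ for all $j\in J_i$.
\item Given the transcript, $r_i^0$ has distance at most $(2i+1)\eps$ from uniform.
\end{itemize}
In round $0$, Bob sends all $\Y_B^j$, so Alice knows all $\Y^j$. Alice then sends all $q_0^j$ and her shares of all $r_0^j$. Claim~\ref{claim:step} gives the invariants. Round $i\geq1$ has five messages.
\begin{enumerate}
\item For $j\in J_{i-1}$, Alice sends $q_i^j$ and her share of $r_i^j$.
\item Bob sends all $r_{i-1}^j$. Now Alice knows all $q_i^j$.
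\item For $j\in J_i\setminus J_{i-1}$, Alice sends $q_i^j$ and her share of $r_i^j$.
\item For $j\in J_i$, Bob sends his share of $r_i^j$.
\item Alice sends the remaining $q_i^j$ and her remaining shares. In the last round she also sends $\A$.
\end{enumerate}
Before the very last message, Alice sends at most $tm+O(\sigma^8)\leq d-k^*$ bits, if $C_1$ is large. Bob sends at most $(t+2)d$ bits. So $\Y_A^0$ and $\X_B^0$ always meet the entropy condition of Claim~\ref{claim:step}.

Apply the claim to messages 1 and 2, with Bob as party 1, an empty first message, and source $\Y_A^0$. As $\Y_B^0$ is in the transcript, $q_i^0$ has distance at most $2i\eps$ from uniform after message 2. Next apply the claim to messages 3, 4 and 5, with Alice as party 1 and source $\X_B^0$. Message 3 is empty if $\beta_i^0=0$, and has at most $b$ bits if $\beta_i^0=1$. In both cases the distance grows by at most $\eps$, and the invariants are restored. Finally, $J_{2\ell}=\{1,\dots,t'\}$, so the invariants after round $2\ell+1$ give \eqref{eq:cbgoal}.
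\end{proof}

\section{Sumset sources generate their own seeds}\label{sec:seed}

In this section we prove Theorem~\ref{thm:seed}. All hidden constants are absolute.

\subsection{The construction}

\subsubsection*{Parameters}

Put $\mu=\lceil\log^2n\rceil$, $L=\lceil\log n/\log\Lambda\rceil+1$, and $H=2L+1$. The bounds on $\Lambda$ give
\begin{equation}\label{eq:key}
(100\mu)^H\leq\Lambda^{O(1)}\qquad\text{and}\qquad n\leq\Lambda^{L-1}\leq n^2.
\end{equation}
We choose the following in order.
\begin{enumerate}
\item Let $t_H=\Lambda$ and $t_j=100\mu t_{j+1}$ for $0\leq j<H$. Let $\eta_j=2^{-3\mu t_j}$.
\item Let $t^*=\Lambda t_0$ and $\sigma=4\mu t^*$. Let $d$ be the seed length in Lemma~\ref{lem:cb} for $t=t^*$, $\ell=m=\mu$, and this $\sigma$.
\item Let $h_1=(t^*+4)d$ and $h_{i+1}=2\mu h_i$. Let $N_i=4h_L\Lambda^{i-1}$ and $n_1=\mu N_1$. Let $\CB$ be the function of Lemma~\ref{lem:cb} for sources of $n_1$ bits.
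\item Let $E:\F_2^{n_1}\times\zo^s\to\F_2^d$ be a linear $(h_1,1/4)$-extractor. Since $n_1=\Lambda^{O(1)}$ and $h_1/d\geq\Lambda$, we can take $s=O(\log\Lambda)$.
\item Let $k_0=\lceil C_0(s+\log^2(4\mu))\rceil=O(\log\Lambda)$ and $q=\max\{2^{k_0},4h_L\Lambda\}$. Let $D$ be the least power of two that is at least $q\Lambda^3(4\mu)^H$. Let $Q$ be the least power of two above $D^2N_L$.
\end{enumerate}
By \eqref{eq:key}, each of $t_0,d,h_L,n_1,q,D$ is $\Lambda^{O(1)}$, while $Q$ and $D^H$ are $n^{O(1)}$. The forest below thus has $n^{O(1)}$ vertices. As $n$ is large, $2^\mu$ exceeds $Q$, $D^2$, and $4\Lambda$ times the number of vertices. In particular, strings in $\F_Q^{N_1}$ can be padded to $n_1$ bits.

Lemma~\ref{lem:ext} also gives a $(k_0,1/4)$-extractor $\Samp:\zo^{2\log D}\times[J]\to\zo^s$, whose number of seeds is $J\leq2^{C_0\log^2(4\mu)}\leq\Lambda$.

Let $p\in(0,1)$ solve $p=(1-p)^D$. Since $(1-1/D)^D\geq1/D$ and $p\leq e^{-pD}$, we have
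\begin{equation}\label{eq:p}
1\leq Dp\leq\ln D\leq\mu.
\end{equation}
Let $p_0$ be a multiple of $2^{-\mu}$ with $|p_0-p|\leq2^{-\mu}\leq p^2$. Let $D'$ be the least integer with $(1-p_0)^{D'}\leq1/2$. Then $D'\leq1/p\leq D$.

\subsubsection*{The forest}

Take $K$ trees of height $H$, with the leaves at height $0$. Each root has $D'$ children, and every other non-leaf has $D$ children. A vertex of height $2i$, where $1\leq i\leq L$, is a \emph{node of level $i$}. A vertex of odd height below $H$ is a \emph{row}. Number the grandchildren of each node by $\nu\in\{0,\dots,D^2-1\}$.

Each node $v$ of level $i$ carries an $\F_2$-linear map $\Phi_v:\F_2^n\to\F_Q^{N_i}$. All nodes of level $L$ carry the same injection. If $v$ has level $i\geq2$ and $c$ is its $\nu$th grandchild, then $\Phi_c=\FRS_\nu\circ\Phi_v$, with $N=N_i$ and $N'=N_{i-1}$ in Lemma~\ref{lem:frs}.

On input $w\in\F_2^n$, each vertex gets a value in $\zo$. Let the leaf $c$ be the $\nu$th grandchild of the node $v$, and put $u=\Phi_v(w)$. Compute
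\begin{equation}\label{eq:leaf}
\sum_{l\in[J]}\CB\bigl(u,\ E(u,\Samp(\nu,l)),\ (c,l)\bigr)\in\F_2^\mu,
\end{equation}
where the pair $(c,l)$ is written as $\mu$ bits of advice. Set $x_c=1$ if this string, read as an integer, is less than $p_02^\mu$, and set $x_c=0$ otherwise. Every other vertex $v$ gets the value
\[
x_v=\prod_{c\text{ child of }v}(1-x_c).
\]
The output $\Seed(w)$ is the list of values of the $K$ roots. It is computable in polynomial time, since $\F_Q$ and $\gamma$ can be found by exhaustive search and $p_0$ by binary search. Note that the value of a node $v$ depends on $w$ only through $\Phi_v(w)$.

\subsection{Living nodes have few dead grandchildren}\label{sec:alive}

Fix independent $\A,\B\sim\F_2^n$, with no assumption on their entropy, and evaluate the forest on $\A+\B$. We give each node $v$ two lists, working from the bottom up.

Suppose $v$ has level $1$. Call $y\in\F_2^d$ \emph{$(v,\zeta)$-heavy} if $\Pr[E(\Phi_v(\A),\zeta)=y]>4\cdot2^{-d}$. Let $\cL_v^A$ be the set of $u$ such that $E(u,\zeta)$ is $(v,\zeta)$-heavy for more than half of the seeds $\zeta$. Let $\cL_v^B$ be the set of $u$ with $\Pr[\Phi_v(\B)=u]>2^{-h_1}$.

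Suppose $v$ has level $i\geq2$ and grandchildren $c_\nu$. Let $\cL_v^A$ be the set of $u$ such that $\FRS_\nu(u)\in\cL^A_{c_\nu}$ for at least $q$ values of $\nu$. Define $\cL_v^B$ likewise. By symmetry, all nodes of level $L$ have the same two lists.

\begin{definition}
A vertex $v$ is \emph{$A$-alive} if $\Phi_{v'}(\A)\notin\cL^A_{v'}$ for every node $v'$ among $v$ and its ancestors. For the $\nu$th leaf under a node $v'$ of level $1$, we also require an $l\in[J]$ such that $E(\Phi_{v'}(\A),\zeta)$ is not $(v',\zeta)$-heavy for $\zeta=\Samp(\nu,l)$. We define \emph{$B$-alive} in the same way, without the extra requirement on leaves. A vertex is \emph{alive} if it is both $A$-alive and $B$-alive, and \emph{dead} otherwise. Let $\rho_v$ indicate that $v$ is alive.
\end{definition}

Each $\rho_v$ is the indicator of a rectangle. Roots are always alive, a row is alive exactly when its parent is, and the children of a dead vertex are dead.

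\begin{lemma}\label{lem:dead}
Both lists of a node of level $i$ have size at most $2^{h_i}$. An $A$-alive node has fewer than $q$ grandchildren that are not $A$-alive, and the same holds for $B$.
\end{lemma}
\begin{proof}
At level $1$ the bound on $\cL_v^B$ is clear. For each seed, at most a quarter of all strings are heavy. So if $|\cL_v^A|\geq2^{h_1}$, the uniform distribution on $\cL_v^A$ contradicts the guarantee of $E$. At level $i\geq2$, apply Lemma~\ref{lem:frs} with $G=D^2$ and $m=2h_{i-1}\leq h_L$. Its hypotheses hold because $D^22^{h_{i-1}}<2^m$, $m\leq N_{i-1}/2$, and $2(m+1)\Lambda\leq q$. It gives the bound $Q^m\leq2^{h_i}$.

The second statement holds by definition, except on the $A$ side at level $1$. There, the seeds $\zeta$ that give a heavy output form a set of density at most $1/2$. If $2^{k_0}$ values of $\nu$ had all their samples $\Samp(\nu,l)$ in this set, the uniform distribution on those values would contradict the guarantee of $\Samp$.
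\end{proof}

\subsection{The seed is unpredictable}

We bound the value of each vertex using living leaves only. For a leaf, put $v^+=v^-=\rho_vx_v$. For any other vertex, with $c$ ranging over its children, put
\[
v^+=\rho_v\prod_c(1-c^-),\qquad v^-=\prod_c\rho_c(1-c^+).
\]
Induction on the height gives
\begin{equation}\label{eq:sandwich}
v^-\leq\rho_vx_v\leq v^+.
\end{equation}
In the \emph{ideal experiment} we keep $(\A,\B)$, and hence all $\rho_v$, but replace the values of the leaves by fresh independent bits of mean $p_0$. We then recompute all $x_v$ and $v^\pm$, so \eqref{eq:sandwich} still holds. Write $\Eid$ for expectation in this experiment. Given $(\A,\B)$, distinct vertices of the same height are now independent.

\begin{lemma}\label{lem:ideal}
Fix any value of $(\A,\B)$. Every non-root $v$ has $\Eid[v^+]\leq2p$. If the nodes of level $L$ are alive, then every root $v$ has $|\Eid[v^\pm]-1/2|\leq4\Lambda^{-3}$.
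\end{lemma}
\begin{proof}
Call a vertex \emph{clean} if it and all its children are alive. A living non-root has at most $2q$ children that are not clean. Indeed, a living node has at most $2q$ dead grandchildren, by Lemma~\ref{lem:dead}. So at most $2q$ of its rows are unclean. Each of its rows has at most $2q$ dead children, and a living node or leaf is clean.

Put $\delta_j=4qp(4\mu)^j$. By \eqref{eq:p} and the choice of $D$, we have $\delta_j\leq\Lambda^{-3}$ for $j<H$. We show that every $v$ of height $j<H$ satisfies
\[
\Eid[v^+]\leq pe^{\delta_j},\qquad\text{and}\qquad\Eid[v^-]\geq pe^{-\delta_j}\ \text{ if $v$ is clean.}
\]
For leaves this follows from $|p_0-p|\leq p^2$. For the inductive step, let $\theta(y)=-\ln(1-pe^y)$. Then $D\theta(0)=\ln(1/p)$, $\theta(0)\leq2p$, and $0\leq\theta'(y)\leq3p$ for $|y|\leq1/2$. If $v$ is dead then $v^+=0$. If $v$ is alive and has height $j+1$, then
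\[
\Eid[v^+]\leq e^{-(D-2q)\theta(-\delta_j)}\leq pe^{3Dp\delta_j+4qp}\leq pe^{\delta_{j+1}}.
\]
If $v$ is also clean, then $\Eid[v^-]\geq e^{-D\theta(\delta_j)}\geq pe^{-3Dp\delta_j}\geq pe^{-\delta_{j+1}}$.

Finally, suppose the nodes of level $L$ are alive. Then every child $c$ of a root $v$ is clean, so $|\Eid[c^\pm]-p_0|\leq3p\Lambda^{-3}$. As $D'\leq1/p$, the value $\Eid[v^\pm]$ is within $3\Lambda^{-3}$ of $(1-p_0)^{D'}$. This in turn is within $p_0\leq\Lambda^{-3}$ of $1/2$.
\end{proof}

Next we compare the two experiments. The rectangle in the statement is what lets the induction absorb the random dead set.

\begin{lemma}\label{lem:transfer}
Let $R$ be a rectangle, and let $T$ be a set of at most $t_j$ vertices of height $j$. For each $v\in T$, let $\hat v$ be either $v^+$ or $v^-$. Then $\Pi=\one_R\prod_{v\in T}\hat v$ satisfies $|\E[\Pi]-\Eid[\Pi]|\leq\eta_j$.
\end{lemma}
\begin{proof}
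First let $j=0$. Let $R'$ be the rectangle on which $R$ holds and all of $T$ is alive, so that $\Pi=\one_{R'}x_T$. We replace the factors $x_c$ by $p_0$, one at a time. It suffices to show that for $c\in T$ and $S\subseteq T\setminus\{c\}$,
\begin{equation}\label{eq:hybrid}
|\E[\one_{R'}(x_c-p_0)x_S]|\leq J2^{-\sigma},
\end{equation}
since $t_0J2^{-\sigma}\leq\eta_0$. Let $c$ be the $\nu$th leaf under the node $v$. Split $R'$ into $J$ rectangles, according to the first $l$ that witnesses that $c$ is $A$-alive. On one of these, apply Lemma~\ref{lem:cb} with the call $(c,l)$ of \eqref{eq:leaf} as evaluation $0$. The other evaluations are the remaining calls made by $c$ and by $S$. There are at most $t^*$ of them, their advice differs from $(c,l)$, and all their inputs are linear in $\A+\B$. On this rectangle, $E(\Phi_v(\A),\Samp(\nu,l))$ is not heavy and $\Phi_v(\B)\notin\cL_v^B$, which gives \eqref{eq:cbhyp}. Replacing the output of call $(c,l)$ by a uniform string turns $x_c$ into a fresh bit of mean $p_0$. This proves \eqref{eq:hybrid}.

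Now let $T$ have height $j+1$, and put $t=t_{j+1}$ and $r=t_j=100\mu t$. Let $\cC$ be the set of children of $T$, so $|\cC|\leq tD$. By the definition of $v^\pm$,
\[
\Pi=\one_{R'}\prod_{c\in\cC}(1-\hat c)
\]
for a rectangle $R'$ and suitable choices $\hat c\in\{c^+,c^-\}$. Put $\Pi_S=\one_{R'}\prod_{c\in S}\hat c$. In both experiments, Fact~\ref{fact:bonf} shows that $\Pi$ is within $\sum_{|S|=r}\Pi_S$ of $\sum_{|S|<r}(-1)^{|S|}\Pi_S$. By Lemma~\ref{lem:ideal} and \eqref{eq:p},
\[
\Eid\sum_{|S|=r}\Pi_S\leq\binom{tD}{r}(2p)^r\leq\Bigl(\frac{2et\mu}{r}\Bigr)^r\leq16^{-r}.
\]
There are at most $2^{\mu r}$ sets $S$ of size at most $r$, and the inductive hypothesis applies to each $\Pi_S$. Therefore $|\E[\Pi]-\Eid[\Pi]|\leq2^{\mu r}\eta_j+2\cdot16^{-r}\leq\eta_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seed}, part 1]
Take $c_0$ large enough that $\kappa\geq h_L+\Lambda+3$. Let $R$ be the rectangle on which the nodes of level $L$ are alive. These nodes share one injection and one pair of lists, so $R$ fails with probability at most $2\cdot2^{h_L-\kappa}\leq2^{-K}/4$. Index the bits of $z$ by the roots. By \eqref{eq:sandwich},
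\[
\one_R\cdot\one[\Seed(\A+\B)=z]\leq\one_R\prod_{z_v=1}v^+\prod_{z_v=0}(1-v^-).
\]
By Lemma~\ref{lem:ideal}, the right side has ideal expectation at most $(1/2+4\Lambda^{-3})^K\leq1.5\cdot2^{-K}$. It expands into at most $2^K$ signed terms covered by Lemma~\ref{lem:transfer}. So its real expectation is larger by at most $2^K\eta_H\leq2^{-K}/4$. The three bounds add up to $2^{1-K}$.
\end{proof}

\subsection{The seed is close to a short sum of rectangles}

Put $\psi_v=\rho_vx_v$. By \eqref{eq:sandwich} and Lemmas~\ref{lem:ideal} and~\ref{lem:transfer}, every set $S$ of at most $t_j$ vertices of height $j<H$ satisfies
\begin{equation}\label{eq:moments}
\E[\psi_S]\leq(2p)^{|S|}+\eta_j.
\end{equation}
This controls the living vertices. To separate out the dead ones, write, for each non-leaf $v$,
\begin{equation}\label{eq:split}
\psi_v=\Gamma_v\prod_{c\text{ child of }v}(1-\psi_c),\qquad\text{where}\qquad\Gamma_v=\rho_v\prod_{c\text{ dead child of }v}(1-x_c).
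\end{equation}

\begin{lemma}[Dead vertices are cheap]\label{lem:cheap}
There is $\chi=\Lambda^{O(1)}$ such that $\|\psi_v\|\leq2^\chi$ for every leaf $v$, and $\|\Gamma_v\|\leq2^\chi$ for every other vertex $v$.
\end{lemma}
\begin{proof}
We give a protocol. The players first say whether $v$ is alive on their side. If $v$ is dead, the answer is $0$. If $v$ is a living node, then $\Gamma_v=1$.

If $v$ has height $0$ or $1$, Alice sends $\Phi_{v'}(\A)$ for the node $v'$ of level $1$ above $v$. Bob now knows the values of the relevant leaves and which of them are alive, and he announces the answer.

If $v$ is a higher row, Alice names each child $c$ that is not $A$-alive, together with the position of $\Phi_c(\A)$ in $\cL_c^A$. Bob then knows $\Phi_c(\A+\B)$, and announces $x_c$. They repeat this with the roles reversed. By Lemma~\ref{lem:dead}, the cost is $O(q(\mu+h_L))$ bits.

If $v$ is a root, its children share one map and one pair of lists. If they are alive then $\Gamma_v=1$. Otherwise one player sends a single position, and the other announces $\Gamma_v$.
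\end{proof}

Now fix $f$ and $g$, and take two copies of the forest. Evaluate the first on $\A+\B$ and the second on $f(\A)+g(\B)$. In the second copy, define the lists and living vertices from the independent sources $f(\A)$ and $g(\B)$. Then \eqref{eq:moments}, \eqref{eq:split} and Lemma~\ref{lem:cheap} hold within each copy. We assume nothing about the correlation between the copies.

\begin{lemma}\label{lem:approx}
Let $T$ be a set of at most $t_j$ vertices of height $j$, taken from both copies. Then there is a function $P_T$ with $\E|\psi_T-P_T|\leq\eta_j$ and $\log\|P_T\|\leq(j+1)(\chi+\mu)t_0$.
\end{lemma}
\begin{proof}
For $j=0$, take $P_T=\psi_T$. Now let $T$ have height $j+1$, put $t=t_{j+1}$ and $r=t_j$, and let $\cC$ be the set of children of $T$. By \eqref{eq:split}, $\psi_T=\Gamma_T\prod_{c\in\cC}(1-\psi_c)$. Define
\[
P_T=\Gamma_T\sum_{S\subseteq\cC,\ |S|<r}(-1)^{|S|}P_S.
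\]
The sum has at most $2^{\mu r}$ terms and $\|\Gamma_T\|\leq2^{\chi t}$, which gives the bound on the norm.

Let $\mathbf N$ and $\mathbf N'$ count the $c\in\cC$ with $\psi_c=1$ in the first and second copy. Since $\Gamma_T$ is Boolean, Fact~\ref{fact:bonf} and the inductive hypothesis give
\[
\E|\psi_T-P_T|\leq2^{\mu r}\eta_j+\E\binom{\mathbf N+\mathbf N'}{r}\leq2^{-2\mu r}+\E\binom{2\mathbf N}{r}+\E\binom{2\mathbf N'}{r}.
\]
An $r$-subset of $N$ disjoint pairs meets some number $i\in[r/2,r]$ of the pairs, each in one of three ways. Hence $\binom{2N}{r}\leq\sum_{i=r/2}^r3^i\binom Ni$. For such $i$, the bounds \eqref{eq:moments} and \eqref{eq:p} give
\[
\E\binom{\mathbf N}{i}\leq\Bigl(\frac{2et\mu}{i}\Bigr)^i+2^{\mu r}\eta_j\leq9^{-i}+2^{-2\mu r}.
\]
So $\E\binom{2\mathbf N}{r}\leq2\cdot2^{-r/2}$, and the same holds for $\mathbf N'$. The total error is at most $5\cdot2^{-r/2}\leq\eta_{j+1}$.
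\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:seed}, part 2]
Roots have $\psi_v=x_v$. So the indicator in the theorem is a product of $2K$ factors of the form $\psi_v$ or $1-\psi_v$. Expand it into at most $2^\Lambda$ terms $\pm\psi_T$, each with $|T|\leq2K\leq t_H$, and replace each $\psi_T$ by $P_T$. The error is at most $2^\Lambda\eta_H\leq2^{-3\Lambda}$. The logarithm of the norm is at most $\Lambda+(H+1)(\chi+\mu)t_0=\Lambda^{O(1)}$, which is at most $\kappa$ if $c_0$ is large enough.
\end{proof}

\section{From seeds to extractors}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:nm}]
Put $\Lambda=\lfloor k^{1/(10c_0)}\rfloor$. If $C$ is large, Theorem~\ref{thm:seed} applies, with $\kappa\leq k^{1/10}$. Put $\lambda=\lfloor\Lambda^{1/3}\rfloor$, and note that $\lambda=\omega(\log n)$ and $K+\lambda\leq\Lambda$. We use three more ingredients.
\begin{itemize}
\item Let $\CB$ be given by Lemma~\ref{lem:cb}, with $t=1$, $\ell=K+\lambda$, $\sigma=\kappa+5\Lambda$, and $m=\lfloor ck\rfloor$. Since $\sigma^8=O(k^{4/5})$, its seed length satisfies $d\leq k/(5C_0)$ if $c$ is small.
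\item Let $E:\F_2^n\times\zo^K\to\F_2^d$ be a linear $(k,2^{-\lambda})$-extractor. Lemma~\ref{lem:ext} provides one, as $K\geq4C_0\lambda^2$.
\item Let $\hash_z(w)=\sum_{i=1}^nw_i\omega^{i-1}$, where $\omega\in\F_{2^\lambda}$ is given by the first $\lambda$ bits of $z$. (The field can be constructed in polynomial time \cite{Sho90}.) This is linear in $w$, and $\Pr_z[\hash_z(w)=0]\leq n2^{-\lambda}$ for $w\neq0$.
\end{itemize}
The extractor is
\[
\Ext(w)=\CB\bigl(w,\ E(w,z),\ (z,\hash_z(w))\bigr),\qquad\text{where }z=\Seed(w).
\]
Let $\W=\A+\B$ and $\W'=f(\A)+g(\B)$ be as in the definition of non-malleability, and put $\ZZ=\Seed(\W)$ and $\ZZ'=\Seed(\W')$. Every rectangle $R$ and every $z$ satisfy
\begin{equation}\label{eq:rect}
\Pr[\ZZ=z\text{ and }R]\leq2^{1-K}\Pr[R]+2^{-3\Lambda}.
\end{equation}
This is trivial if $\Pr[R]\leq2^{-3\Lambda}$. Otherwise, conditioned on $R$, the sources are independent and have min-entropy at least $k-3\Lambda\geq\kappa$, so part 1 of Theorem~\ref{thm:seed} applies. We use \eqref{eq:rect} to discard two bad events.

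\emph{A heavy seed.} Let $G_z$ be the event that $E(\A,z)$ takes a value whose probability is at most $4\cdot2^{-d}$. Its complement is a rectangle, of probability at most twice the distance of $E(\A,z)$ from uniform. On average over $z$ this is at most $2\cdot2^{-\lambda}$. Summing \eqref{eq:rect} over $z$ shows that $G_{\ZZ}$ fails with probability at most $4\cdot2^{-\lambda}+2^{-2\Lambda}$.

\emph{Equal advice.} If $\W$ and $\W'$ receive the same advice, then $\hash_{\ZZ}(\W+\W')=0$. For fixed $z$, the event $\hash_z(\W+\W')=0$ is a disjoint union of $2^\lambda$ rectangles. Since $\W\neq\W'$, its probability is at most $n2^{-\lambda}$ on average over $z$. By \eqref{eq:rect}, the advice strings are equal with probability at most $2n2^{-\lambda}+2^{-2\Lambda}$.

Now fix a test $\phi:\F_2^m\times\F_2^m\to[0,1]$. Partition the rest of the probability space into at most $2^{2\Lambda}$ cells, according to the two distinct advice strings $(z,\tau)$ and $(z',\tau')$. The indicator of a cell is
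\[
\one[\ZZ=z,\ \ZZ'=z']\cdot F\cdot\one_{G_z},\qquad\text{where }F=\one[\hash_z(\W)=\tau,\ \hash_{z'}(\W')=\tau'].
\]
By linearity, $\|F\|\leq2^{2\lambda}$. On this cell, the two outputs of $\Ext$ equal
\[
\OO^0=\CB(\W,E(\W,z),(z,\tau))\qquad\text{and}\qquad\OO^1=\CB(\W',E(\W',z'),(z',\tau')).
\]
Define $\OO^0,\OO^1$ by these formulas on the whole space, and let $\xi=\phi(\OO^0,\OO^1)-\E_{\U_m}\phi(\U_m,\OO^1)$, so $|\xi|\leq1$. For every rectangle $R$, the rectangle $R\cap G_z$ satisfies \eqref{eq:cbhyp}, since $k\geq5d$. Lemma~\ref{lem:cb} therefore gives $|\E[\one_R\one_{G_z}\xi]|\leq2^{-\sigma}$.

Replace $\one[\ZZ=z,\ \ZZ'=z']$ by the function $P$ from part 2 of Theorem~\ref{thm:seed}. The cell contributes at most
\[
2^{-3\Lambda}+|\E[PF\one_{G_z}\xi]|\leq2^{-3\Lambda}+2^{\kappa+2\lambda-\sigma}\leq2\cdot2^{-3\Lambda}
\]
to the advantage of $\phi$. Adding all cells and both bad events, the advantage is at most $(2n+4)2^{-\lambda}+4\cdot2^{-\Lambda}\leq2^{-\lambda/2}$. This is at most $2^{-k^c}$ if $c$ is small.
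\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sumset}]
Apply Theorem~\ref{thm:nm} with $f(a)=a+(1,0,\dots,0)$ and $g(b)=b$, and drop the second output.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
For independent sources $\X,\Y$ and a permutation $\pi$ of the $2n$ coordinates, write $\pi(\X,\Y)=\pi(\X,0)+\pi(0,\Y)$. Tampering with $\X$ and $\Y$ separately tampers with the two summands separately. If one of the tampering functions has no fixed points, the sum always changes. So Theorem~\ref{thm:nm} applies with length $2n$.

Chattopadhyay and Liao \cite{CL22} show that every space-$s$ source on $n$ bits with min-entropy at least $2s+2k'+O(\log(n/\eps))$ is $O(\eps)$-close to a convex combination of $(n,k')$-sumset sources. Take $k'=k/3$ and $\eps=2^{-\sqrt k}$, and apply Theorem~\ref{thm:sumset}.
\end{proof}

\section{Open problems}\label{sec:open}

\begin{itemize}
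\item Can the entropy be lowered to $\mathrm{polylog}(n)$? Section~\ref{sec:final} loses only a polynomial factor, so it would suffice to prove Theorem~\ref{thm:seed} for polylogarithmic $\Lambda$. Our loss comes from the depth of the forest, through \eqref{eq:key}.
\item Can the error be lowered to $2^{-\Omega(k)}$ for $k=n^\delta$? In our proof, both the number of leaves in a term and the cost of each leaf grow with $\log(1/\eps)$.
\item Can polynomials of constant degree achieve negligible error at entropy $n^\delta$, as conjectured in \cite{AGMR25}?
\end{itemize}

\end{document}
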